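\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Mt}{\widetilde M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\lh}{|\log h|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title[The distribution of the Loschmidt echo]{On the distribution of the Loschmidt echo on negatively curved manifolds}
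\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M,g_0)$ be a closed negatively curved manifold of dimension $n\geq2$. We perturb $g_0$ by a static Gaussian conformal factor with correlation length $h^\beta$ and golden rule rate $\Gamma$, and we find the limiting distribution of the Loschmidt echo of a localized plane wave at times $t$ proportional to $\lh$. The echo amplitude has asymptotically the law of $e^{-\Gamma t/2}+\sigma Z$. Here $Z$ is a standard complex Gaussian, $\sigma^2=h^{(n-1)\beta+o(1)}e^{-\Lambda t}$, and $-\Lambda$ is a topological pressure of the unperturbed flow.

Thus the echo of an individual perturbation, with no averaging, has a sharp transition. Before an explicit crossover time it is deterministic and obeys the golden rule. Afterwards it decays at the perturbation-independent rate $\Lambda$, and its fluctuations follow the exponential law. On a surface, $\Lambda$ is the Lyapunov exponent predicted by Jalabert and Pastawski if the curvature is constant, and is strictly smaller otherwise.
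\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $n\geq2$ with sectional curvatures in $[-\lambda_+^2,-\lambda_-^2]$, where $\lambda_->0$. For a real function $f\in C^\infty(M)$ put $g_f=e^{-2f}g_0$ and
\[
P_f(h):=-\tfrac{h^2}{2}\Delta_{g_f}.
\]
We let $P_f(h)$ act on $L^2(M,g_0)$ through the unitary multiplication by $e^{-nf/2}$. The \emph{echo amplitude} and the \emph{Loschmidt echo} of a normalized state $\psi_h$ are
\[
A_h(t):=\big\langle e^{-\frac ih tP_f(h)}\psi_h,\;e^{-\frac ih tP_0(h)}\psi_h\big\rangle,
\qquad M_{LE}(t):=|A_h(t)|^2 .
\]
Our goal is to find the law of these quantities as $h\to0^+$, when $f$ is random and $t$ is proportional to $\lh$. The function $f$ does not depend on time. We first specify $f$ and $\psi_h$.

\begin{definition}[Random perturbation]
Fix $\Gamma>0$ and $0<\beta<2/(n+5)$, and set $r=h^\beta$. Let $b\in C_c^\infty(\R^n)$ be radial, nonnegative and supported in the unit ball, with $\int_{\R^{n-1}}\big(\int_\R b(s,z)\,ds\big)^2dz=1$. We regard $b$ also as a function of the radius. With $W$ the real white noise on $M$, define
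\[
F_r(x):=r^{-n/2}\int_M b\big(d(x,y)/r\big)\,W(dy),\qquad f:=h\sqrt{\Gamma/r}\;F_r .
\]
\end{definition}

\begin{remark}
The perturbation is classically negligible: $g_f\to g_0$ in $C^k$, in probability, whenever $\beta<2/(2k+1)$. It is normalized so that the phase $h^{-1}\int f$, taken along a typical geodesic of length $t$, has variance $\Gamma t+o(1)$.
\end{remark}

\begin{definition}[Localized plane wave]
Let $S$ be a Busemann function on the universal cover $\Mt$, with the sign that makes it convex. Let $a\in C_c^\infty(\Mt)$ have $L^2$ norm one, and suppose that $\supp a$ projects injectively to $M$. We take $\psi_h:=ae^{iS/h}$, viewed as a function on $M$.
\end{definition}

For $v\in SM$ let $H(v)$ be the trace of the second fundamental form of the unstable horosphere of $v$. This is the logarithmic rate at which the geodesic flow expands unstable volume. The topological pressure of a function $F$ on $SM$ is $\Pr(F)=\sup_{\mathfrak m}\big(\Ent(\mathfrak m)+\int F\,d\mathfrak m\big)$, where $\mathfrak m$ runs over invariant probability measures. We set
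\[
\Lambda:=-\Pr(-2H)>0,\qquad
T_\beta:=\min\Big\{\frac{\vartheta}{\lambda_+},\ \frac{2-(n+5)\beta}{\Lambda}\Big\}.
\]
Here $\vartheta=1-3\beta/2$ if $n=2$ or $\lambda_+<2\lambda_-$, and $\vartheta=1/2$ otherwise. Note that $\Lambda$ depends only on $g_0$.

\begin{theorem}\label{thm:law}
Let $t_1,\dots,t_k$ depend on $h$, with $t_i/\lh\to\tau_i$ for distinct $\tau_i\in(0,T_\beta)$. Put $\mu_i=e^{-\Gamma t_i/2}$, and let $Z_1,\dots,Z_k$ be independent standard complex Gaussians. There are deterministic $\sigma_i>0$ with
\[
\sigma_i^2=h^{(n-1)\beta+o(1)}e^{-\Lambda t_i}
\]
such that, as $h\to0^+$, every joint moment of the variables $A_h(t_i)/(\mu_i+\sigma_i)$ and their conjugates differs by $o(1)$ from the same moment of the variables
\[
\frac{\mu_i+\sigma_iZ_i}{\mu_i+\sigma_i},\qquad i=1,\dots,k.
\]
\end{theorem}

The two terms have the same exponential order at the crossover time $\tau_c\lh$, where
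\[
\tau_c:=\frac{(n-1)\beta}{\Gamma-\Lambda}\quad\text{if }\Gamma>\Lambda,\qquad \tau_c:=\infty\quad\text{if }\Gamma\leq\Lambda .
\]
Our second result describes the echo of an individual perturbation on the two sides of this time.

\begin{theorem}\label{thm:ind}
Let $t=\tau\lh$ with $0<\tau<T_\beta$. As $h\to0^+$,
\begin{equation}\label{eq:exponent}
-\frac{\log M_{LE}(t)}{\lh}\longrightarrow\min\big\{\Gamma\tau,\ (n-1)\beta+\Lambda\tau\big\}\qquad\text{in probability.}
\end{equation}
More precisely, the following hold.
\begin{enumerate}
\item If $\tau<\tau_c$, then $e^{\Gamma t}M_{LE}(t)\to1$ in $L^p$ for every $p<\infty$.
\item If $\tau>\tau_c$, then $M_{LE}(t)/\E M_{LE}(t)$ converges in law to an exponential variable of mean one, and
\[
\E\big[M_{LE}(t)^p\big]\sim p!\,\big(\E M_{LE}(t)\big)^p\qquad\text{for every integer }p\geq1.
\]
\item The same law is seen along a single echo curve. If $\tau_c<\tau'<\tau''<T_\beta$ and $\varphi$ is bounded and continuous, then, in probability,
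\[
\frac1{\tau''-\tau'}\int_{\tau'}^{\tau''}\varphi\Big(\frac{M_{LE}(\tau\lh)}{\E M_{LE}(\tau\lh)}\Big)d\tau\longrightarrow\int_0^\infty\varphi(x)e^{-x}dx .
\]
\end{enumerate}
\end{theorem}

As an example, take a hyperbolic surface, $\Gamma>1$, and $\beta$ small. Then $\Lambda=1$ and $T_\beta=1-3\beta/2$. The echo follows $e^{-\Gamma t}$ until time $\beta\lh/(\Gamma-1)$. It then fluctuates around $h^{\beta+o(1)}e^{-t}$, a quantity whose exponential order does not involve $\Gamma$. The theorems follow it down to the size $h^{1-\beta/2}$, which is close to the expected saturation level $h$.

\begin{remark}
The proofs apply without change to the random potential $P_0(h)+f$. They do not cover times beyond $T_\beta\lh$, perturbations whose correlation length stays fixed, or initial data that are eigenfunctions or shrinking wave packets.
\end{remark}

\subsection{Motivation}
Two questions lie behind these results. Both appear in the paper of Canzani, Jakobson and Toth \cite{CJT}, which is our starting point.

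\subsubsection*{Loschmidt echo}
Peres \cite{Per} proposed the echo as a measure of the instability of quantum motion. Jalabert and Pastawski \cite{JP} considered a chaotic system, a static disordered potential and a narrow wave packet. A formal semiclassical calculation led them to write the averaged echo as a sum of two terms. The first decays at a rate set by the disorder, identified with the golden rule rate in \cite{JSB}. The second decays at the Lyapunov exponent, independently of the perturbation. Silvestrov, Tworzyd\l o and Beenakker \cite{STB} argued that the average is in fact governed by the mean of the inverse stretching factor, whose decay rate is our $\Lambda$. Individual echo curves were studied numerically in \cite{CPJ}, and their variance heuristically in \cite{PJ}. See \cite{GW} for a recent survey.

There are rigorous results on the echo of coherent states \cite{BS,CR}, on flat tori \cite{RU}, and for random matrices \cite{EHK}. Eswarathasan and Rivi\`ere \cite{ER} proved that perturbed evolutions equidistribute on hyperbolic surfaces. We know of no published proof of the perturbation-independent regime. Theorem \ref{thm:ind} establishes it for individual perturbations, together with the transition and the limit law. Section \ref{sec:rate} shows that in variable curvature the rate is generally not the Lyapunov one, even for a typical perturbation.

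\subsubsection*{Gaussian statistics}
In \cite{CJT} the pointwise values of eigenfunctions propagated by random metrics were studied through their variance and odd moments. With Berry's conjecture \cite{Ber} in mind, the authors asked whether the higher even moments are Gaussian. Theorem \ref{thm:law} answers the analogous question for the echo amplitude of a plane wave: all moments are Gaussian after the crossover, and the amplitude is asymptotically deterministic before it.

Our perturbation is a Gaussian version of the model of Ingremeau and Vogel \cite{IV}, who obtained Gaussian local limits of Lagrangian states at times $o(\lh)$. Moy \cite{Moy} used that model for spectral statistics, on time scales short enough that periodic orbits stay $h^\beta$ apart. Our two regimes correspond to two of the phases found by Derrida, Evans and Speer \cite{DES} for complex weights on a tree, where different branches carry independent weights.

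Neither separation nor independence is available here. A geodesic can revisit the same disorder, wind around a closed orbit, or follow several other geodesics in turn and in either direction, as in the orbit pairs of Sieber and Richter \cite{SR}. The main task is to show that all such configurations are negligible compared with a variance that is itself exponentially small.

\subsection{Outline of the paper}
Section \ref{sec:back} collects geometric facts and reduces $A_h(t)$ to an integral over geodesics. The moments of this integral involve several geodesics at once.

In Section \ref{sec:links} we study how these geodesics overlap. Time spent alone costs $\Gamma/2$ per unit through dephasing. Time spent next to another piece of geodesic costs $\Lambda/2$ per unit through improbability, and triple overlaps cost strictly more.

In Section \ref{sec:moments} we deduce that only isolated geodesics and isolated pairs contribute. This gives Wick's formula and both theorems. Section \ref{sec:rate} compares $\Lambda$ with the Lyapunov exponents.

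\section{Background and Notation}\label{sec:back}

The constants $C,c>0$ are independent of $h$, and $X\asymp Y$ means $cY\leq X\leq CY$. We write $h^{o(1)}$ for a positive quantity whose logarithm is $o(\lh)$, of either sign. All times are $O(\lh)$.

Let $\cG$ be the deck group, fix $o\in\supp a$, and let $\cD\ni o$ be a bounded Borel fundamental domain. Its translates $g\cD$ are called \emph{cells}. Let $G^s$ be the geodesic flow on $SM$, with the Sasaki distance, and fix $\kappa$ such that $G^s$ is $e^{\kappa|s|}$-Lipschitz.

\subsection{Jacobians and pressure}
Put $N=\nabla S$, let $\Phi^s$ be the flow of $N$, and write $\gamma_x(s)=\Phi^s(x)$. These curves are unit speed geodesics. For $x,y\in\Mt$ set $J(x,y)=\exp\int_x^yH$, the integral being taken along the geodesic from $x$ to $y$. We use the following standard facts; see \cite{FH} and \cite[Chapters 3, 6, 7 and 9]{PPS}.

\begin{enumerate}[(F1)]
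\item The covariant derivatives of $S$ of positive order are bounded. We have $\nabla^2S=\cU(N)$, where $\cU(v)$ is the second fundamental form of the unstable horosphere of $v$. It vanishes on $v$ and is at least $\lambda_-$ on $v^\perp$. The function $\cU$ is H\"older continuous. It is $C^1$ if $n=2$ or $\lambda_+<2\lambda_-$ \cite{HP}.
\item $J(x,y)\asymp J(y,x)$, and $J(x,y)$ changes by a bounded factor when $x$ and $y$ move by a bounded distance.
\item $\Pr(-H)=0$. For every large fixed $R$ and $p=1,2,3$,
\[
\sum_{g\in\cG:\ |d(o,go)-s|\leq R}J(o,go)^{-p}\asymp e^{s\Pr(-pH)},\qquad s\geq0.
\]
\end{enumerate}

By (F1), for $s\geq0$ the map $\Phi^{-s}$ is $1$-Lipschitz and contracts horospheres by $e^{-\lambda_-s}$. So if $\gamma,\gamma'$ are integral curves of $N$ with $d(\gamma(T),\gamma'(T))$ bounded, then
\begin{equation}\label{eq:contr}
\dist\big(\gamma'(T-s),\gamma(\R)\big)\leq Ce^{-\lambda_-s}\dist\big(\gamma'(T),\gamma(\R)\big),\qquad s\geq0 .
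\end{equation}
Let $\nu$ be the probability measure $|a|^2dx$ on $\Mt$.

\begin{lemma}\label{lem:J}
\begin{enumerate}
\item There is $c_1>0$ such that $J(x,y)^{-1}\leq Ce^{-(\Lambda/2+c_1)d(x,y)}$.
\item For $s\geq0$, the image of $\nu$ under $\Phi^s$ has density at most $CJ(o,y)^{-1}$ at $y$.
\item For every ball $U\subset\Mt$ we have $\int_UJ(x,\gamma_x(t))^{-1}dx\geq c_Ue^{-\Lambda t}$ for $t\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equilibrium state $\mathfrak m$ of $-3H$ has positive entropy. Hence
\[
\tfrac23\Pr(-3H)<\Ent(\mathfrak m)-2\int H\,d\mathfrak m\leq-\Lambda .
\]
Now (1) follows from (F2) and from (F3) with $p=3$, since one term is at most the sum. Part (2) holds because the Jacobian of $\Phi^s$ at $x$ is $J(x,\gamma_x(s))$.

For (3), let $U_0$ be the concentric ball of half the radius. The cone $\bigcup_{s\geq0}\Phi^sU_0$ is a neighborhood of a point at infinity. Since $\cG$ acts minimally on $\partial\Mt$, finitely many translates of the cone cover the complement of a compact set. By (F2) and (F3), for large $t$ the integral of $J(o,y)^{-2}$ over the part of the cone where $|d(o,y)-t|\leq C$ is therefore at least $ce^{-\Lambda t}$. This region is covered by boundedly many sets $\Phi^sU$ with $|s-t|\leq C$. Finally, for such $s$ we have $\int_{\Phi^sU}J(o,y)^{-2}dy\asymp\int_UJ(x,\gamma_x(t))^{-1}dx$.
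\end{proof}

\subsection{Reduction to classical phases}
Define
\[
\theta_t(x):=\frac1h\int_0^tf(\gamma_x(s))\,ds,\qquad m(t):=\int e^{-i\theta_t(x)}\,d\nu(x).
\]
The approximation $A_h\approx m$ is known in physics as the dephasing representation \cite{Van}. We justify it by a WKB construction on the cover, in the spirit of \cite{Sch,IV}.

\begin{proposition}\label{prop:deph}
Let $3\beta/2<\alpha<1/2$. Assume that $\lambda_+\tau<1/2$, or that $\cU$ is $C^1$ and $\lambda_+\tau<1-\alpha$. Then for $0\leq t\leq\tau\lh$ and every $p<\infty$,
\[
\big(\E|A_h(t)-m(t)|^p\big)^{1/p}\leq h^{1-2\alpha+o(1)} .
\]
\end{proposition}

\begin{proof}
Each $\nabla^jF_r(x)$ is Gaussian with variance $O(r^{-2j})$. Apply the Sobolev embedding at scale $r$ and Chebyshev's inequality. Outside an event of probability $O(h^\infty)$, we get $|f|\leq h^{1-\alpha}$ and $|\nabla^jf|\leq h^{1-j\alpha}$ for any fixed finite range of $j\geq1$. Since $|A_h|,|m|\leq1$, we may assume these bounds.

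Let $\cS$ be the class of functions of $(t,y)$ whose $j$-th derivatives in $y$ are bounded by $h^{-j\alpha}\lh^{C_j}$, for as many $j\geq0$ as needed. The map $\Phi^{-s}$ is $1$-Lipschitz and $N$ has bounded derivatives. By induction in the variational equations, the higher derivatives of $\Phi^{-s}$ grow at most polynomially in $s$. Thus solving $(\partial_t+N)u=v$ with zero initial data maps $\cS$ to itself.

With $w=e^{2f}$ we have $P_f=-\frac{h^2}2\dv(w\nabla\cdot)+h^2Y$, where $Y=-\frac n8\Delta w+\frac{n^2}{32}|\nabla w|^2/w$. For a function $e^{i(S-t/2)/h}B$, the Schr\"odinger equation reads $ih(\partial_t+N+\frac12\Delta S)B=fB+RB$, with
\[
R=\Big(\frac{w-1}2-f\Big)-ih\Big((w-1)N+\tfrac12\dv\big((w-1)N\big)\Big)-\frac{h^2}2\dv(w\nabla\cdot)+h^2Y .
\]
Put $\varrho=J(\Phi^{-t}y,y)^{-1}$, $\Theta=\theta_t(\Phi^{-t}y)$ and $B=\varrho^{1/2}e^{-i\Theta}\tilde a$. The equation becomes $ih(\partial_t+N)\tilde a=R'\tilde a$, where $R'$ is the conjugate of $R$ by $\varrho^{1/2}e^{-i\Theta}$. Since $\nabla\log\varrho$ and $h^\alpha\nabla\Theta$ lie in $\cS$, the operator $R'$ maps $\cS$ to $h^{2-2\alpha}\cS$.

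Take $a_0=a\circ\Phi^{-t}$, and solve $ih(\partial_t+N)a_{j+1}=R'a_j$ with zero initial data. Then $a_j\in h^{j(1-2\alpha)}\cS$ is supported in $\Phi^t(\supp a)$. A long enough finite sum $\tilde a=\sum a_j$ gives an approximate solution $\Psi_f$ on $\Mt$, with an error smaller than any prescribed power of $h$. Its support meets $O(h^{-C})$ cells. By Duhamel's formula, $\sum_g\Psi_f\circ g$ approximates the true solution on $M$. The same applies with $f=0$, so
\[
A_h(t)=\sum_{g\in\cG}\int_{\Mt}\Psi_f(y)\,\overline{\Psi_0(gy)}\,dy+O(h).
\]
The term $g=\mathrm{id}$ equals $m(t)+O(h^{1-2\alpha}\lh^C)$, by the substitution $y=\Phi^tx$.

For $g\neq\mathrm{id}$ the integrand has an amplitude in $\cS$ and the phase $\phi/h$, with $\phi=S-S\circ g$. Let $y$ be in its support. The geodesics leaving $y$ in the directions $-\nabla S$ and $-\nabla(S\circ g)$ reach $\supp a$ and $g^{-1}\supp a$ at time $t$. These sets are at distance at least $c$. By Rauch's comparison theorem,
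\[
\varsigma:=|\nabla\phi(y)|\geq ce^{-\lambda_+t}\geq ch^{\lambda_+\tau}.
\]
Each integration by parts gains $h\varsigma^{-1}(h^{-\alpha}+\varsigma^{-1})$, up to logarithms. This is a positive power of $h$ if $\lambda_+\tau<1/2$.

If $\cU$ is $C^1$, then $|\nabla^2\phi|\leq C|\nabla\phi|$, so $|\nabla\phi|\asymp\varsigma$ on the unit ball around $y$. Interpolation with (F1) gives $|\nabla^j\phi|\leq C_j\varsigma^{1-\alpha}$ near $y$ for $j\geq2$. The gain improves to $h\varsigma^{-1}h^{-\alpha}$, which is a positive power of $h$ if $\lambda_+\tau<1-\alpha$. In both cases the terms $g\neq\mathrm{id}$ add up to $O(h)$.
\end{proof}

\section{Linked trajectories}\label{sec:links}

From now on $t_1,\dots,t_q$ is a fixed list of the times in Theorem \ref{thm:law}, with repetitions allowed. Two of them either coincide or differ by at least $c\lh$. Fix signs $\epsilon_j=\pm1$, and write $m^{+}=m$ and $m^-=\overline m$. Since the phases are Gaussian,
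\begin{equation}\label{eq:mom}
\E\prod_{j=1}^qm^{\epsilon_j}(t_j)=\int e^{-V/2}\,d\nu^q,\qquad V:=\Var\Big(\sum_j\epsilon_j\theta_{t_j}(x_j)\Big).
\end{equation}
We call $(x_1,\dots,x_q)\in(\supp a)^q$ a \emph{configuration}, and $\gamma_j:=\gamma_{x_j}$ its $j$-th \emph{strand}.

\subsection{Links and variances}
Let $\iota=\min\{1,\mathrm{inj}(M)/10\}$, and set
\[
\ell:=\lh^{1/2},\qquad \eta:=re^{\ell}=r\,h^{o(1)} .
\]
A \emph{site} is a pair $(j,s)$ with $s\in\R$, and $v(j,s)\in SM$ is the projection of $\dot\gamma_j(s)$. Two sites $(j,s)$ and $(k,s')$ are \emph{separated} if $j\neq k$ or $|s-s'|\geq\iota$. They are \emph{$\rho$-linked}, with sign $\pm$, if they are separated and $d(v(j,s),\pm v(k,s'))\leq\rho$.

A \emph{link} is a pair of $\eta$-linked sites with $0\leq s\leq t_j$ and $0\leq s'\leq t_k$. A site with $0\leq s\leq t_j$ is \emph{lonely} if it belongs to no link. We write $u$ for the total length of the set of lonely sites.

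The following three rules hold as long as all the tolerances in them stay below a small constant.
\begin{enumerate}[(L1)]
\item If $(j,s)$ and $(k,s')$ are $\rho$-linked with sign $\pm$, then $(j,s+\zeta)$ and $(k,s'\pm\zeta)$ are $\rho e^{\kappa|\zeta|}$-linked. We call this \emph{continuation}.
\item If $(j,s)$ and $(j,s')$ are $\rho$-linked and $|s-s'|\leq A$, with $A\geq1$, then $(j,s)$ is $\rho e^{CA}$-linked with sign $+$ to $(j,s-p)$ for some $p\in[A,2A]$.
\item If strand $j$ has a link with itself whose later site has time in $[T-A,T]$, with $A\geq1$, then $(j,T)$ is $\eta e^{CA}$-linked to a site $(j,s)$ with $-3A\leq s\leq T-A$.
\end{enumerate}
To check them, note that $v(j,s)$ and $-v(j,s')$ are at distance at least $c$ when $|s-s'|\leq\iota$. So separation persists under continuation, which gives (L1). In (L2) the sign must be $+$, as one sees by continuing towards the midpoint. Adding up $O(A)$ translates of the link then gives the claim. For (L3), apply (L2) if the two times differ by at most $A$, and then continue the later site to time $T$.

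\begin{lemma}\label{lem:var}
The following hold uniformly in the configuration.
\begin{enumerate}
\item $V\geq\Gamma u-o(1)$.
\item If the strands are divided into groups and no link joins different groups, then $V$ is the sum of the corresponding variances of the groups, up to $o(1)$.
\item $\Var\theta_{t_j}(x_j)\geq\Gamma t_j-o(1)$, with equality up to $o(1)$ if strand $j$ has no link with itself.
\end{enumerate}
\end{lemma}

\begin{proof}
The covariance $c_r(x,y)=\E F_r(x)F_r(y)$ is nonnegative and bounded, and it vanishes for $d(x,y)>2r$. We have
\[
V=\frac\Gamma r\sum_{j,k}\epsilon_j\epsilon_k\int_0^{t_j}\!\!\int_0^{t_k}c_r\big(\gamma_j(s),\gamma_k(s')\big)\,ds'ds .
\]
Pairs of sites that are not separated contribute with a positive sign. By the normalization of $b$, for any geodesic $\gamma$,
\begin{equation}\label{eq:near}
\int_{|s'-s|<\iota}c_r\big(\gamma(s),\gamma(s')\big)\,ds'=r\big(1+O(r)\big).
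\end{equation}

Next we bound the contribution of separated pairs that are not links. Cut the strands into intervals of length at most $\iota$, and fix two such intervals. Suppose that $(s_1,s_1')$ and $(s_2,s_2')$ are two pairs of times in them at which the geodesics are within $2r$ of each other. The map $(x,y)\mapsto\exp_x^{-1}y$ is Lipschitz. So the velocities at $s_1$ and $s_1'$ agree, up to sign, within $Cr/|s_1-s_2|$. If the first pair is separated and is not a link, it follows that $|s_1-s_2|\leq Cr/\eta$. For given $s$, the time $s'$ is confined to an interval of length $4r$. The pairs in question thus have measure at most $Cr^2/\eta$. Summing over intervals, their total contribution to $V$ is $O(\lh^2r/\eta)=o(1)$ in absolute value.

This proves (2) and (3). For (1), split $\sum\epsilon_j\theta_{t_j}(x_j)=X_1+X_2$, where $X_1$ is the integral over the lonely sites. Then $V\geq\Var X_1+2\operatorname{Cov}(X_1,X_2)$. No link occurs in the right side. By \eqref{eq:near}, its non-separated pairs contribute at least $\Gamma u-o(1)$.
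\end{proof}

The next lemma estimates the cost of a link at the endpoint of a strand.

\begin{lemma}\label{lem:tube}
Fix $T$ and a cell, and parametrize the integral curves of $N$ by the point $y=\gamma(T)$ in that cell. For small $\rho$, each of the following sets of $y$ has volume at most $C\lh\,\rho^{n-1}$:
\begin{enumerate}
\item those whose projection to $M$ is within $\rho$ of a given geodesic segment of length $O(\lh)$;
\item those for which the site at time $T$ is $\rho$-linked to a site of the same curve at a time $s\in[-C\lh,T-\ell]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the volume of a tube. In (2), fix the integer part of $s$ and the $g\in\cG$ for which $g\dot\gamma(s)$ is $\rho$-close to $\pm\dot\gamma(T)$. There are $O(\lh)$ choices, because the cell and the integer part of $s$ determine $\gamma(s)$ up to a bounded distance.

Let $\gamma,\gamma'$ be two solutions with these data, at times $s,s'$. Put $D=\dist(\gamma'(T),\gamma(\R))$. The point $\gamma'(T)$ is within $\rho$ of $g\gamma'(s')$. By \eqref{eq:contr}, the latter is within $Ce^{-\lambda_-\ell}D$ of a point $g\gamma(s'')$ with $|s''-s|\leq C$. That point is within $C\rho$ of $\gamma(\R)$, since $g\dot\gamma(s)$ is $\rho$-close to $\pm\dot\gamma(T)$. Hence $D\leq C\rho+Ce^{-\lambda_-\ell}D$, so $D\leq C\rho$. All solutions with these data lie in one tube of radius $C\rho$.
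\end{proof}

\subsection{Counting overlaps}
Consider a configuration in which every strand has a link. Let $T_j$ be the least multiple of $\ell$ that exceeds by at least $10\ell$ the time of every non-lonely site of strand $j$. Sites with $0\leq s\leq T_j-10\ell$ are called \emph{interior}. Cut $[0,T_j]$ into \emph{blocks} of length $\ell$. There are $O(\ell)$ blocks in total.

The \emph{past} of a block of strand $j$ consists of:
\begin{itemize}
\item the times in $[-\lh,0]$ on all strands;
\item the times in $[0,T_k]$ on the strands $k<j$;
\item the earlier blocks of strand $j$.
\end{itemize}
A block is \emph{old} if it stays within distance $1$ of a $\cG$-translate of a segment of length $\ell$ in its past, run in either direction. It is \emph{fresh} if it is not old and contains a non-lonely site. Let $\cO$ and $\cF$ be the unions of the old and of the fresh blocks. Define the \emph{excess}
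\[
X:=|\cO|-|\cF| .
\]
Continuation over a block, preceded by (L2) with $A=10\ell$ when needed, gives the following criterion.
\begin{enumerate}[(L4)]
\item[(L4)] Suppose that $(j,s)$ lies in a block and is $r^{1/4}$-linked to $(k,s')$, with $s'\geq-\lh/2$. The block is old in each of the following cases: $s'\leq-\ell$; or $k<j$ and $s'\leq T_k-\ell$; or $k=j$ and $s'\leq s+10\ell$.
\end{enumerate}
We call two time intervals of equal length \emph{parallel} if, under an isometry between them, corresponding sites are $r^{1/2}$-linked.

\begin{lemma}\label{lem:count}
\begin{enumerate}
\item We always have $X\geq-o(\lh)$. Moreover $X\geq\Delta/3-o(\lh)$ in each of the following cases:
\begin{enumerate}[(a)]
\item three intervals of length $\Delta$ of interior sites are pairwise parallel, under compatible isometries;
\item an interval of length $\Delta$ of interior sites is parallel to an interval of times in $[-\lh/2,-\ell]$.
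\end{enumerate}
\item Fix $T_1,\dots,T_q$ and the integer parts of $u$ and $X$. Let $\mathcal W\subset\cG^q$ be the set of $(g_j)$ such that some configuration with these data has $\gamma_j(T_j)\in g_j\cD$ for all $j$. Then
\[
\sum_{(g_j)\in\mathcal W}\ \prod_jJ(o,g_jo)^{-1}\leq h^{o(1)}\exp\Big(-\frac\Lambda2\Big(\sum_jt_j-u\Big)-c_1X\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first match fresh time with old time. For each fresh block $B$, choose a link with a site in $B$ and continue it over $B$. This gives an isometry $\pi$ from $B$ to a time interval, such that $z$ and $\pi(z)$ are $\eta e^{\kappa\ell}$-linked. By (L4), the other site of the chosen link is on a strand of higher index, or more than $10\ell$ later on the same strand. By (L4) again, $\pi(z)\in\cO$ whenever the time of $\pi(z)$ is nonnegative. That time is always at least $-\ell$.

Let $\cF^\circ$ be obtained by removing a unit interval from both ends of each fresh block. Suppose that $z,z'\in\cF^\circ$ and $d(v(\pi z),\pm v(\pi z'))\leq r^{1/2}$. If $z$ and $z'$ were separated, they would be $r^{1/4}$-linked, and (L4) would make one of their blocks old. So they lie in the same block, less than $\iota$ apart. It follows that $\pi$ is injective on $\cF^\circ$, and that no two sites of $\pi(\cF^\circ)$ are $r^{1/2}$-linked. In particular the set
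\[
\mathcal E:=\cO\setminus\pi(\cF^\circ)
\]
is a union of $O(\ell)$ intervals, and $|\mathcal E|=X+O(\ell)$.

This proves the first claim in (1). In case (a), consider three corresponding sites. By (L4) at least two of them are in $\cO$, and at most one is in $\pi(\cF^\circ)$. So one is in $\mathcal E$, and $3|\mathcal E|\geq\Delta$. In case (b), the sites of the first interval are in $\cO$ by (L4). None of them equals $\pi(z)$ with $z\in\cF^\circ$, because (L4) would then make the block of $z$ old. So $|\mathcal E|\geq\Delta$.

We turn to (2). Define $g_{j,i}\in\cG$ by $\gamma_j(i\ell)\in g_{j,i}\cD$. There are boundedly many choices for $g_{j,0}$. Attach to the $i$-th block $B$ of strand $j$ the \emph{letter} $g_B=g_{j,i-1}^{-1}g_{j,i}$. Then $|d(o,g_Bo)-\ell|\leq C$, and $J_B:=J(o,g_Bo)\asymp\exp\int_BH$ by (F2).

The \emph{pattern} of a configuration records which blocks are old and which are fresh. For each old block it also records the strand, the direction and, to the nearest integer, the position of a segment in its past that it follows. There are at most $(C\lh)^{C\ell}=h^{o(1)}$ patterns.

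Given the pattern and the preceding letters, the letter of an old block has at most $C$ possible values. Indeed, the endpoints $p,p'\in\Mt$ of the segment that it follows are known up to a bounded distance. At positive times this follows from the preceding letters and the convexity of the distance. At negative times it holds because $\Phi^{-s}$ is $1$-Lipschitz. The letter is then of the form $g^{-1}g'$, with $go$ and $g'o$ at bounded distance from $p$ and $p'$.

By (F2), the integral of $H$ over $\pi(\cF^\circ)\cap\cO$ equals $\int_\cF H+O(\ell)$. Applying Lemma \ref{lem:J}(1) to the intervals of $\mathcal E$, we get
\[
\int_\cO H\geq\int_\cF H+\Big(\frac\Lambda2+c_1\Big)X-O(\ell).
\]
Therefore
\[
\prod_jJ(o,g_jo)^{-1}\leq h^{o(1)}e^{-(\Lambda/2+c_1)X}\prod_{B\text{ fresh}}J_B^{-2}\prod_{B\text{ neither old nor fresh}}J_B^{-1}.
\]
Now sum over the letters for a fixed pattern. By (F3), each fresh block contributes at most $Ce^{-\Lambda\ell}$. Every other block, old or not, contributes at most $C$. The sum is at most
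\[
h^{o(1)}e^{-\Lambda|\cF|-(\Lambda/2+c_1)X}=h^{o(1)}e^{-\frac\Lambda2(|\cO|+|\cF|)-c_1X}.
\]
Every non-lonely site lies in $\cO\cup\cF$, so $|\cO|+|\cF|\geq\sum t_j-u$. Summing over patterns finishes the proof.
\end{proof}

\section{Moments}\label{sec:moments}

Let $\cL$ be the set of configurations in which every strand has a link. Such a configuration is \emph{paired} if its strands can be divided into pairs $\{j,j'\}$ such that $t_j=t_{j'}$, some link joins $j$ to $j'$, and no link joins different pairs. Let $\cP\subset\cL$ be the set of paired configurations. Put
\[
\Gamma_*:=\min\{\Gamma,\Lambda\},\qquad\omega_j:=\big(r^{n-1}e^{-\Gamma_*t_j}\big)^{1/2}.
\]
Both theorems will follow from the next estimate.

\begin{proposition}\label{prop:main}
We have $\int_\cL e^{-\Gamma u/2}d\nu^q\leq h^{o(1)}\prod_j\omega_j$. If $\Gamma>\Lambda$, there is $c>0$ such that
\[
\int_{\cL\setminus\cP}e^{-\Gamma u/2}\,d\nu^q\leq Ch^c\prod_j\omega_j .
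\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to volumes.} Fix the $T_j$ and the integer parts of $u$ and $X$. There are $h^{o(1)}$ choices. Parametrize a configuration by the endpoints $y_j=\gamma_j(T_j)$. By Lemmas \ref{lem:J}(2) and \ref{lem:count}(2), the integral of $e^{-\Gamma u/2}$ over any set of configurations with these data is at most
\begin{equation}\label{eq:master}
h^{o(1)}\exp\Big(-\frac{\Gamma_*}2\sum_jt_j-\frac{\Gamma-\Gamma_*}2\,u-c_1X\Big)\,\mathcal V .
\end{equation}
Here $\mathcal V$ is the largest volume that the corresponding points $(y_1,\dots,y_q)$ occupy in a product of cells.

\smallskip
\emph{Step 2: the last links.} The last non-lonely site of strand $j$ has a link with some strand $k(j)$. Fix the map $k$. By continuation, $(j,T_j)$ is $rh^{o(1)}$-linked to a site of strand $k(j)$. If $k(j)=j$, then by (L3) we may take the time of that site to be at most $T_j-\ell$. By Lemma \ref{lem:tube}, with the other endpoints fixed, this condition confines $y_j$ to a set of volume $r^{n-1}h^{o(1)}$.

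View the conditions as edges $j\to k(j)$. Delete one edge from each cycle of length at least two, and keep the loops. We can now integrate the variables one at a time, always choosing a vertex to which no other remaining vertex points. If $e$ edges were kept, this gives
\[
\mathcal V\leq r^{(n-1)e}h^{o(1)} .
\]
We have $e\geq q/2$. Since $X\geq-o(\lh)$, the first claim follows. Moreover $e\geq(q+1)/2$ unless $k$ is an involution without fixed points.

\smallskip
\emph{Step 3: negligible configurations.} Now let $\Gamma>\Lambda$. Put $\Delta=\delta\lh$, with $\delta>0$ fixed and small. We require that $200\Delta$ be smaller than $\lh/2$, than every $t_j$, and than every nonzero $|t_j-t_k|$. We also require that continuing a link for a time $200\Delta$, or applying (L3) with $A=6\Delta$, give a tolerance below $r^{3/4}$.

By \eqref{eq:master} and Step 2, we gain a positive power of $h$ if $u\geq\Delta$, if $X\geq\Delta/4$, or if $k$ is not an involution without fixed points. We discard these configurations and write $j'=k(j)$. We also discard those in which, for some $j$, the site $(j,T_j)$ is $r^{1/2}$-linked to a site $(i,s)$ of one of the following two kinds:
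\begin{enumerate}[(i)]
\item $-\lh\leq s\leq T_i-\Delta$, with $i$ arbitrary;
\item $i\notin\{j,j'\}$ and $s=O(\lh)$.
\end{enumerate}
To see that this is allowed, first integrate $y_{j'}$ using the edge $j'\to j$. No other edge that we need involves $y_j$. In case (i), by \eqref{eq:contr}, $y_j$ projects to within $r^{1/2}+Ce^{-\lambda_-\Delta}$ of a geodesic segment that depends only on the cell of $y_i$. In case (ii), it projects to within $r^{1/2}$ of strand $i$, which belongs to another pair. In both cases Lemma \ref{lem:tube}(1) shows that integrating $y_j$ gains an extra positive power of $h$. Each of the other pairs still gives $r^{n-1}h^{o(1)}$.

\smallskip
\emph{Step 4: the remaining configurations are paired.} Since $u<\Delta$, every interval of length $\Delta$ in $[0,t_j]$ contains a non-lonely site. Hence $t_j-\Delta\leq T_j\leq t_j+11\ell$, and all times in $[0,t_j-\Delta]$ are interior. Since $X<\Delta/4$, neither (a) nor (b) of Lemma \ref{lem:count} occurs.

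Choose a link of strand $j$ at a time in $[t_j-5\Delta,t_j-4\Delta]$, and continue it to time $T_j$. It is not a link of $j$ with itself, by (L3) and (i). By (ii), it therefore joins $j$ to $j'$. Its sign is $+$, since otherwise the continuation would move at least $3\Delta$ backwards along $j'$, contrary to (i). So it has the form $(j,s),(j',s+d)$. Using (i) once more, we get
\begin{equation}\label{eq:d}
|t_j+d-t_{j'}|\leq5\Delta .
\end{equation}

We claim that this link persists backwards. Suppose that $(j,s)$ and $(j',s+d)$ are obtained from a link by a continuation of length at most $20\Delta$, and that both times are at least $10\Delta$ away from the ends of their strands. This holds for $s=t_j-20\Delta$. Choose a link $(j,s_1),(i,s_1')$ with $s_1\in[s-2\Delta,s-\Delta]$. Over one of the intervals $[s_1-2\Delta,s_1-\Delta]$ and $[s_1+\Delta,s_1+2\Delta]$, its continuation consists of interior sites of strand $i$. The corresponding sites of $j$ and $j'$ are interior too. Since (a) does not occur, the sites on $i$ and $j'$ cannot all be separated. So $i=j'$, the new link has sign $+$, and $s_1'-s_1=d+O(r^{3/4})$.

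Repeat this a bounded number of times, until one of the two times falls below $10\Delta$. By continuation we obtain
\begin{equation}\label{eq:persist}
\begin{gathered}
(j,s)\text{ and }(j',s+d)\text{ are }Cr^{3/4}\text{-linked}\\
\text{whenever }s\leq t_j\text{ and }\min\{s,s+d\}\geq-2\Delta .
\end{gathered}
\end{equation}
If $t_j\neq t_{j'}$, then $|d|\geq195\Delta$ by \eqref{eq:d}. Taking $\min\{s,s+d\}\in[-2\Delta,-\Delta]$ in \eqref{eq:persist} then produces case (b), which is excluded. Hence $t_j=t_{j'}$ and $|d|\leq5\Delta$.

Finally, suppose that a link $(j,s),(i,s')$ joins different pairs. By (ii), $s\leq t_j-50\Delta$ and $s'\leq t_i-50\Delta$. Continue the link over the interval $[s+10\Delta,s+13\Delta]$ of strand $j$. By \eqref{eq:persist}, this interval is also parallel to an interval of interior sites of $j'$. Its image on strand $i$ contains an interval of length $\Delta$ which either is interior or has times in $[-\lh/2,-\ell]$. These are cases (a) and (b), and both are excluded. So the configuration is paired.
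\end{proof}

It remains to bound the contribution of one pair from below. For two strands of length $t$ with opposite signs, define
\begin{equation}\label{eq:sigma}
\sigma(t)^2:=\int\mathbf 1\{\text{a link joins the two strands}\}\;e^{-V/2}\,d\nu^2 .
\end{equation}

\begin{lemma}\label{lem:sigma}
If $\Gamma>\Lambda$, then $\sigma(t)^2=h^{o(1)}r^{n-1}e^{-\Lambda t}$.
\end{lemma}

\begin{proof}
The upper bound follows from Lemma \ref{lem:var}(1) and Proposition \ref{prop:main}.

For the lower bound, let $U$ be a ball on whose double $|a|\geq c$, and let $x\in U$. Consider the points $x'=\Phi^{d}(x'')$, where $|d|$ is less than a small constant, $x''$ is on the horosphere of $x$, and the horospherical distance from $\gamma_x(t)$ to $\gamma_{x''}(t)$ is at most $r/t$. The same bound on the distance holds at all earlier times. In particular the strands of $x$ and $x'$ have a link.

The variables $F_r(\gamma_x(s))-F_r(\gamma_{x''}(s))$ have variance $O(t^{-2})$. Two of them are independent unless the corresponding points of $\gamma_x$ are within $4r$ of each other in $M$. This happens for a set of pairs of times of measure $O(t^2r)$. So $\Var(\theta_t(x)-\theta_t(x''))\leq C$. The difference $\theta_t(x'')-\theta_t(x')$ consists of two integrals over intervals of length $|d|$, so it has bounded variance too. Thus $V\leq C$.

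The points $\gamma_{x'}(t)$ fill a set of volume at least $c(r/t)^{n-1}$. On it, the image of $\nu$ under $\Phi^t$ has density at least $cJ(x,\gamma_x(t))^{-1}$. Integrating over $x\in U$ and using Lemma \ref{lem:J}(3), we get $\sigma(t)^2\geq c(r/t)^{n-1}e^{-\Lambda t}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:law}}
If $\Gamma>\Lambda$, take $\sigma_j=\sigma(t_j)$. If $\Gamma\leq\Lambda$, take $\sigma_j^2=r^{n-1}e^{-\Lambda t_j}$, which is $o(\mu_j^2)$. Since all $\tau_i<T_\beta$, we can apply Proposition \ref{prop:deph} with $\alpha$ so close to $3\beta/2$ that $2-4\alpha>(n-1)\beta+\Lambda\tau_i$ for all $i$. Then $A_h(t_j)-m(t_j)=o(\sigma_j)$ in every $L^p$. By H\"older's inequality it suffices to prove the theorem for $m$.

We first note that a random strand is unlikely to have any link. Fix some other strands. If the random strand has a link with one of them or with itself, then (L1) or (L3) puts it in one of the two situations of Lemma \ref{lem:tube}, at some integer time $T$ and with $\rho=rh^{o(1)}$. Sum over $T$ and over cells, using Lemma \ref{lem:J}(2) and (F3) with $p=1$. Uniformly in the other strands, we obtain
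\begin{equation}\label{eq:rare}
\nu\{x:\text{ the strand of }x\text{ has a link}\}\leq r^{n-1}h^{o(1)}=o(1).
\end{equation}

Split the integral \eqref{eq:mom} according to the set $K$ of strands that have a link. The integrand is positive, so Lemma \ref{lem:var}(2),(3) and \eqref{eq:rare} give
\begin{equation}\label{eq:split}
\E\prod_jm^{\epsilon_j}(t_j)=\sum_{K\subset\{1,\dots,q\}}(1+o(1))\,I(K)\prod_{j\notin K}\mu_j .
\end{equation}
Here $I(\emptyset)=1$. Otherwise $I(K)$ is the integral of $e^{-V/2}$ over $\cL$, formed with the strands in $K$ only.

If $\Gamma\leq\Lambda$, then $\omega_j=r^{(n-1)/2}\mu_j$. By Lemma \ref{lem:var}(1) and Proposition \ref{prop:main}, every term with $K\neq\emptyset$ is $o(\prod\mu_j)$. This proves the theorem in that case.

Let $\Gamma>\Lambda$, so that $\omega_j=h^{o(1)}\sigma_j$ by Lemma \ref{lem:sigma}. By Proposition \ref{prop:main}, we may restrict $I(K)$ to paired configurations, with an error $o(\prod_K\sigma_j)$. Fix the pairing. By Lemma \ref{lem:var}(2), we may replace $V$ by the sum of the variances $V_{jj'}$ of the pairs, at the cost of a factor $1+o(1)$.

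We may then drop the condition that no link joins different pairs. Indeed, the configurations added in this way lie in $\cL\setminus\cP$. They satisfy $\sum V_{jj'}\geq\Gamma u-o(1)$, by Lemma \ref{lem:var}(1) applied to each pair. So Proposition \ref{prop:main} bounds their contribution by $o(\prod_K\sigma_j)$.

The integral now factors over the pairs. A pair with opposite signs gives $\sigma_j^2$, by \eqref{eq:sigma}. For a pair with equal signs, the positivity of $c_r$ and Lemma \ref{lem:var}(3) give $V_{jj'}\geq2\Gamma t_j-o(1)$. By \eqref{eq:rare}, such a pair gives $o(\mu_j^2)$. Inserting this into \eqref{eq:split}, we get
\[
\E\prod_jm^{\epsilon_j}(t_j)=\sum\ \prod_{\text{pairs }\{j,j'\}}\sigma_j^2\prod_{\text{unmatched }j}\mu_j+o\Big(\prod_j(\mu_j+\sigma_j)\Big).
\]
The sum is over the partial matchings of $\{1,\dots,q\}$ whose pairs have equal times and opposite signs. By Wick's formula, it is the corresponding moment of the variables $\mu_i+\sigma_iZ_i$ and their conjugates. \qed

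\subsection{Proof of Theorem \ref{thm:ind}}
Apply Theorem \ref{thm:law} with the single time $t=\tau\lh$, and write $\mu,\sigma$ for $\mu_1,\sigma_1$. Along any sequence $h\to0$ on which $\mu/(\mu+\sigma)$ has a limit $\xi$, the method of moments shows that $A_h(t)/(\mu+\sigma)$ converges in law to $\xi+(1-\xi)Z$. This variable has no atom at $0$, which gives \eqref{eq:exponent}.

If $\tau<\tau_c$, then $\sigma=o(\mu)$. All moments of $A_h(t)/\mu$ tend to $1$, and (1) follows. If $\tau>\tau_c$, then $\mu=o(\sigma)$, and $A_h(t)/\sigma\to Z$ in law and in moments. Since $|Z|^2$ is exponential with mean one, this gives (2).

For (3), let $Y_h(\tau)$ be the integrand and let $\bar\varphi=\int_0^\infty\varphi(x)e^{-x}dx$. Theorem \ref{thm:law} with two times shows that $\E[(Y_h(\tau_1)-\bar\varphi)(Y_h(\tau_2)-\bar\varphi)]\to0$ for $\tau_1\neq\tau_2$. Dominated convergence in $(\tau_1,\tau_2)$ gives convergence in $L^2$. \qed

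\section{The rate $\Lambda$}\label{sec:rate}

We end by comparing $\Lambda$ with the rate predicted in \cite{JP}. Let $\mathfrak m_L$ be the Liouville probability measure on $SM$. Then $\chi:=\int H\,d\mathfrak m_L$ is the sum of the positive Lyapunov exponents, and $\Ent(\mathfrak m_L)=\chi$ by Pesin's formula. The following is a standard consequence of the thermodynamic formalism \cite{FH}.

\begin{proposition}
We have $(n-1)\lambda_-\leq\Lambda\leq\chi$. Equality $\Lambda=\chi$ holds if and only if $\mathfrak m_L$ is the measure of maximal entropy. In particular $\Lambda=n-1$ in curvature $-1$, and $\Lambda<\chi$ on every surface of nonconstant negative curvature.
\end{proposition}

\begin{proof}
The first inequality follows from $\Pr(-2H)\leq\Pr(-H)-\min H$. Testing the pressure on $\mathfrak m_L$ gives $\Pr(-2H)\geq-\chi$, with equality exactly when $\mathfrak m_L$ is the equilibrium state of $-2H$. Now $\mathfrak m_L$ is the equilibrium state of $-H$. Two H\"older potentials have the same equilibrium state if and only if their difference is cohomologous to a constant. So equality holds exactly when $H$ is cohomologous to a constant, that is, when $\mathfrak m_L$ has maximal entropy. On a surface this forces constant curvature, by a theorem of Katok \cite{Kat}.
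\end{proof}

By Theorem \ref{thm:ind}, the gap between $\Lambda$ and $\chi$ is not an effect of rare perturbations dominating an average. For the states considered here, $\Lambda$ is the decay rate of a typical individual echo after the crossover.

\end{document}
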